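# Spectral gap without moments, and limit theorems for random matrix products under the classical moment conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every strongly irreducible and proximal random walk on $\mathrm{GL}_d(\mathbb R)$, we construct a Banach space on which the transfer operator has a spectral gap. No moment assumption is needed. We deduce the local limit theorem under a second moment, and the Edgeworth expansion with error $o(n^{-(p-2)/2})$ under a moment of order $p$, for every real $p\ge2$. No Cramér or Diophantine condition is imposed. The results hold for the norm cocycle, the operator norm, the coefficients and the spectral radius. We also prove stable local limit theorems, and the local limit theorem for Cartan and Jordan projections under a second moment.

## 1. Introduction

Let $d\ge2$ and $G=\mathrm{GL}_d(\mathbb R)$. Let $g_1,g_2,\dots$ be independent with law $\mu$, and put $A_n=g_n\cdots g_1$. We use the Euclidean norm and its operator norm. Except in Theorem 3, the closed semigroup $\Gamma_\mu$ generated by $\operatorname{supp}\mu$ is assumed to be

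- *strongly irreducible*: it preserves no finite union of proper nonzero subspaces;
- *proximal*: it contains a matrix with a simple dominant eigenvalue.

Put $L(g)=\log\max(\|g\|,\|g^{-1}\|)$. We say that $\mu$ has a *moment of order $p$* if $\mathbb E L(g_1)^p<\infty$. Under a second moment, Benoist and Quint [BQa] proved that $(\log\|A_n\|-n\lambda)/\sqrt n$ converges in law to $\mathcal N(0,s^2)$, where $\lambda$ is the Lyapunov exponent and $s>0$.

Let $\mathbb S$ be the set of $d\times d$ matrices of norm one. An *observable* is one of the sequences
$$Z_n=\log\|yA_nx\|\quad(x,y\in\mathbb S),\qquad Z_n=\log\rho(A_n),$$
where $\rho$ is the spectral radius. Taking each of $x,y$ to be the identity or a rank one orthogonal projection gives $\log\|A_n\|$, $\log\|A_nv\|$ and $\log|\langle v',A_nv\rangle|$ for unit vectors $v,v'$. The value $-\infty$ is allowed, and we set $0^{it}=0$.

### Previous results

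**Exponential moments.** Le Page [LP] proved a spectral gap on Hölder functions, the Berry–Esseen bound and a local limit theorem (LLT). See [BQb] for reductive groups, [DKWa] for coefficients, and [GQX] for the LLT for arbitrary matrix norms without proximality. Xiao, Grama and Liu [XGL] proved the first-order Edgeworth expansion for coefficients, and asked how to relax the exponential moment. Fernando and Pène [FP] obtained expansions of all orders for the norm cocycle from Li's estimate [Li] for split groups. Hafouta [Ha] treats bounded, non-identically distributed matrices under conditions on the supports.

**Polynomial moments.** Improving on [CDMPa], Cai, Shao, Xiao and Zhang [CSXZ] proved the Berry–Esseen rate $O(n^{-(p-2)/2})$ for $\log\|A_nv\|$ and $\log\|A_n\|$ under a moment of order $p\in(2,3]$. For coefficients and the spectral radius, slower rates are proved in [CDMPb]. General criteria for first-order expansions under weak dependence appear in [JWZ]. On $\mathrm{SL}_2(\mathbb C)$, Dinh, Kaufmann and Wu [DKWb] used a Sobolev space to prove the LLT for the norm cocycle under a second moment. Under a third moment they also obtained Berry–Esseen bounds and the LLT for coefficients.

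To my knowledge, neither the LLT under a second moment nor the first Edgeworth term under a third moment was known in general dimension.

### New results

Write $\Phi$ and $\phi$ for the standard normal distribution function and density.

**Theorem 1 (Edgeworth expansion).** *Suppose $\mu$ has a moment of order $p\ge2$, and let $q=\lfloor p\rfloor$. For each observable there are polynomials $Q_j$, independent of $n$, such that*
$$\sup_{u\in\mathbb R}\Big|\mathbb P\Big(\frac{Z_n-n\lambda}{s\sqrt n}\le u\Big)-\Phi(u)-\phi(u)\sum_{j=1}^{q-2}\frac{Q_j(u)}{n^{j/2}}\Big|=o\big(n^{-(p-2)/2}\big).\tag{1}$$
*The error is uniform over all observables, and the degrees and coefficients of the $Q_j$ are uniformly bounded.*

The case $2<p\le3$ sharpens the rate of [CSXZ] and extends it to coefficients and the spectral radius. Proposition 11 shows that the moment exponent is sharp. For sums of independent real variables, (1) is false in general without a condition of Cramér type. Here it holds even for finitely supported $\mu$.

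**Theorem 2 (local limit theorems).** *The following limits are uniform in $u\in\mathbb R$ and in the observable.*

*(a) If $\mu$ has a second moment, there is $c>0$ such that, uniformly for $e^{-c\sqrt n}\le\ell\le n^{1/4}$,*
$$\frac{s\sqrt n}{\ell}\,\mathbb P\big(Z_n-n\lambda\in[u,u+\ell]\big)-\phi\Big(\frac u{s\sqrt n}\Big)\to0 .$$

*(b) Make no moment assumption. Suppose that $(\log\|A_n\|-b_n)/a_n$ converges to a nondegenerate law for some $a_n>0$ and $b_n\in\mathbb R$. Then this law is stable. If $f$ is its density, then for each $\ell>0$,*
$$\frac{a_n}{\ell}\,\mathbb P\big(Z_n-b_n\in[u,u+\ell]\big)-f(u/a_n)\to0 .$$

Péneau [Pb] verifies the hypothesis of (b) on $\mathrm{SL}_d(\mathbb R)$ when $\log\|g_1\|$ has infinite variance and lies in the domain of attraction of a stable law.

Next let $\mathbf G$ be the group of real points of a connected semisimple linear algebraic group of real rank $r\ge1$. Let $\mathsf c,\mathsf j:\mathbf G\to\mathfrak a$ be its Cartan and Jordan projections. For $\mathrm{SL}_d(\mathbb R)$, they list the logarithms of the singular values and of the moduli of the eigenvalues. Suppose that $\Gamma_\mu$ is Zariski dense in $\mathbf G$ and that $\mathbb E\|\mathsf c(g_1)\|^2<\infty$. By [BQa], there is $\vec\lambda\in\mathfrak a$ such that $(\mathsf c(A_n)-n\vec\lambda)/\sqrt n$ converges to a nondegenerate Gaussian law. Let $\phi_\mu$ be its density.

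**Theorem 3 (semisimple groups).** *Under these hypotheses, for $Z_n=\mathsf c(A_n)$ or $Z_n=\mathsf j(A_n)$ and every $F\in C_c(\mathfrak a)$,*
$$\sup_{u\in\mathfrak a}\Big|n^{r/2}\,\mathbb EF(Z_n-n\vec\lambda-u)-\phi_\mu(u/\sqrt n)\int F\Big|\to0.$$

All three theorems rest on a spectral result. For $g\in G$, $x\in\mathbb S$ and a nonzero matrix $y$, put $g\cdot x=gx/\|gx\|$ and $\sigma(y,x)=\log\|yx\|$. Note that $|\sigma(g,x)|\le L(g)$. Define
$$P_t\varphi(x)=\int e^{it\sigma(g,x)}\varphi(g\cdot x)\,d\mu(g),\qquad \varphi_{y,t}(x)=\|yx\|^{it}.$$
Then $\mathbb E\|yA_nx\|^{it}=P_t^n\varphi_{y,t}(x)$.

**Theorem 4 (spectral gap).** *Suppose $\mu$ has a moment of order $p\ge0$; the case $p=0$ is no assumption. There is a Banach space $\mathcal B$ of bounded Borel functions on $\mathbb S$, with $\|\cdot\|_\infty\le\|\cdot\|_{\mathcal B}$ and $\|\varphi_{y,t}\|_{\mathcal B}\le C(1+|t|)$, on which the following hold.*

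*(a) The map $t\mapsto P_t$ is continuous in operator norm. If $p\ge1$, then as $t\to0$ it equals a polynomial of degree at most $\lfloor p\rfloor$ plus $o(|t|^p)$.*

*(b) $\|P_0^n-\Pi_0\|\le2\theta^n$, where $\theta<1$ and $\Pi_0$ is a projection onto the constants.*

*(c) For $0<t_1<t_2<\infty$ there are $C,c>0$ such that*
$$\|P_t^n\|\le C(1+|t|)\exp\Big(-\frac{cn}{\log(2+|t|)}\Big)\qquad(t_1\le|t|<t_2).$$
*If $p\ge1$, one may take $t_2=\infty$.*

**Method.** Section 2 shows that long products factorize up to an exponentially small error. It builds on the pivoting idea of Gouëzel [Go]. Péneau [Pa] used that idea to prove exponential contraction for matrices without moments, and observed its stability under perturbations of $\mu$. We prove the statement we need directly, by a short counting argument. Section 3 defines $\mathcal B$ by measuring oscillations along a walk with slightly *heavier* tails than $\mu$, which avoids any loss of moments. Section 4 obtains cancellation from cross-ratios at a stopping time, in the spirit of Dolgopyat [Do].

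Constants may depend on $\mu$, $p$ and the frequency cutoffs, but not on $n$, $t$ or the matrices $x,y,z$.

## 2. Factorization of long products

For $g\in G$, let $\gamma(g)=\|\wedge^2g\|/\|g\|^2$, the ratio of the second singular value to the first. Choose unit vectors $u_g,v_g$ measurably so that
$$g=\|g\|\,(u_gv_g^{T}+E_g),\qquad \|E_g\|=\gamma(g),\qquad E_gv_g=E_g^Tu_g=0.\tag{2}$$

We use a classical theorem of Furstenberg and Guivarc'h–Raugi, which needs no moments [BL, Part A, Chapter III].

**Fact.** *Let $R_n=g_1\cdots g_n$. Almost surely $\gamma(R_n)\to0$ and the line $[u_{R_n}]$ converges. The law $\nu$ of the limit gives zero mass to every hyperplane.*

By transposition, $[v_{A_n}]$ converges almost surely, and its limit law $\nu^*$ also gives zero mass to hyperplanes.

Call a random unit vector $\xi$ *$(\kappa,\delta)$-spread* if $\mathbb P(\|T\xi\|<\kappa\|T\|)\le\delta$ for every linear map $T$ from $\mathbb R^d$ to a Euclidean space.

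**Lemma 5.** *For every $\delta>0$ there is $\kappa\in(0,1)$ such that $u_{A_n}$ and $v_{A_n}$ are $(\kappa,\delta)$-spread for all large $n$.*

*Proof.* For each $T$ there is a unit vector $e$ with $\|T\xi\|\ge\|T\||\langle e,\xi\rangle|$ for all $\xi$. If the claim failed for $u_{A_n}$, there would be $n_k\to\infty$ and unit vectors $e_k\to e$ with $\mathbb P(|\langle e_k,u_{A_{n_k}}\rangle|<1/k)>\delta$. Since $[u_{A_n}]$ converges in law to $\nu$, this gives $\nu(e^\perp)\ge\delta$, a contradiction. The same argument applies to $v_{A_n}$. ∎

The next lemma is a form of the avalanche principle [GS].

**Lemma 6.** *Let $0<a\le1$ and $h_i,T_i\in G$. Suppose $\gamma(h_i)\le a^2/16$ for $i\le k$, and $|v_{h_i}^TT_iu_{h_{i+1}}|\ge a\|T_i\|$ for $i<k$. Then $M=h_1T_1h_2\cdots T_{k-1}h_k$ satisfies*
$$\gamma(M)\le4^{-k},\qquad\angle([u_M],[u_{h_1}])\le a/4,\qquad\angle([v_M],[v_{h_k}])\le a/4.$$

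*Proof.* Normalize all factors to have norm one, and put $\varepsilon=a^2/16$. Let $x_k=u_{h_k}$ and $x_i=h_iT_ix_{i+1}/\|h_iT_ix_{i+1}\|$.

If $\angle([x_{i+1}],[u_{h_{i+1}}])\le a/8$, then $|v_{h_i}^TT_ix_{i+1}|\ge a/2$. By (2), it follows that $\|h_iT_ix_{i+1}\|\ge a/2$ and $\angle([x_i],[u_{h_i}])\le2\varepsilon/a=a/8$. By induction these bounds hold for all $i<k$, so $\|Mv_{h_k}\|\ge(a/2)^{k-1}$.

Also $\|\wedge^2M\|\le\varepsilon^k$. Hence both $\gamma(M)$ and
$$\sin\angle([u_M],[x_1])=\frac{\|Mv_M\wedge Mv_{h_k}\|}{\|M\|\,\|Mv_{h_k}\|}$$
are at most $\varepsilon4^{-(k-1)}$. This gives the first two claims, and transposition gives the third. ∎

**Proposition 7.** *There are $C,\varepsilon_0>0$ and $\vartheta\in(0,1)$ with the following property. Let $\mu'$ be a probability measure within $\varepsilon_0$ of $\mu$ in total variation, and let $A$ have law $\mu'^{*n}$. Fix nonzero matrices $x,y$ and $z\in G$. Outside an event of probability at most $C\vartheta^n$, we have $\gamma(A)\le C\vartheta^n$, $yAx\ne0$, and*
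$$\big|\log\|yAx\|-\log\|yA\|-\log\|Ax\|+\log\|A\|\big|\le C\vartheta^n,\tag{3}$$
$$\big|\log\rho(zA)-\log\|AzA\|+\log\|A\|\big|\le C\vartheta^n.\tag{4}$$

*Proof.* Choose $\delta>0$ with $9(3\delta)^{1/80}\le e^{-1}$. Take $\kappa$ from Lemma 5 and put $\varepsilon=\kappa^4/16$. Choose $m$ such that, for all $l\ge m$, Lemma 5 applies to $A_l$ and $\mathbb P(\gamma(A_l)>\varepsilon)\le\delta$. Put $\varepsilon_0=\delta/(2m)$.

We may assume that $N=\lfloor n/m\rfloor$ is large. Write $A=b_1\cdots b_N$ with independent blocks of lengths in $[m,2m)$, and put $u_i=u_{b_i}$, $v_i=v_{b_i}$. Replacing $\mu$ by $\mu'$ changes the law of a block by at most $\delta$. Thus $u_i$ and $v_i$ are $(\kappa,2\delta)$-spread, and $\mathbb P(\gamma(b_i)>\varepsilon)\le2\delta$. For a fixed $T$, the event that $\gamma(b_i)>\varepsilon$ or $\|Tu_i\|<\kappa\|T\|$ has probability at most $3\delta$.

*Step 1: a long aligned chain.* Scan $j=1,\dots,N$ while maintaining an increasing list of indices, the *stack*, which is initially empty. Let $i$ be its last element, if there is one, and put $T_{ij}=b_{i+1}\cdots b_{j-1}$. At each step make the first applicable move.

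- **Discard.** If $\gamma(b_j)>\varepsilon$, or if $i$ exists and $\|T_{ij}u_j\|<\kappa\|T_{ij}\|$, pass to $j+1$.
- **Remove.** If $i$ exists and $|v_i^TT_{ij}u_j|<\kappa\|T_{ij}u_j\|$, delete $i$ from the stack and keep $j$.
- **Push.** Append $j$ to the stack and pass to $j+1$.

Every index $i$ in the final stack has $\gamma(b_i)\le\varepsilon$. Consecutive indices $i<j$ in it satisfy $|v_i^TT_{ij}u_j|\ge\kappa^2\|T_{ij}\|$.

A run is described by a word of at most $2N$ moves, and there are at most $2\cdot9^N$ such words. Fix a word. It determines, non-randomly, the pair $(i,j)$ examined at each step. We bound the probability of this word in two ways.

Its discards concern distinct indices $j$. The discard condition at $j$ depends only on $b_1,\dots,b_j$, and has conditional probability at most $3\delta$ given $b_1,\dots,b_{j-1}$. So a word with $k$ discards has probability at most $(3\delta)^k$.

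Its removals concern distinct indices $i$. The removal inequality at $i$ depends only on $b_i,\dots,b_N$, and has conditional probability at most $2\delta$ given $b_{i+1},\dots,b_N$. So a word with $k$ removals also has probability at most $(3\delta)^k$.

If the final stack omits more than $N/40$ indices, there were more than $N/80$ discards or more than $N/80$ removals. This has probability at most $2\cdot9^N(3\delta)^{N/80}\le2e^{-N}$.

*Step 2: choice of endpoints.* Put $N'=\lfloor N/3\rfloor$ and consider the $N'^2$ pairs $(i,j)$ with $i\le N'$ and $j>N-N'$. Write
$$B=b_1\cdots b_{i-1},\qquad D=b_{j+1}\cdots b_N,\qquad T=DzB.$$
We impose eight conditions, two on each line:

1. $i$ and $j$ lie in the final stack;
2. $\|y'Bu_i\|\ge\kappa\|y'B\|$ for $y'=y$ and $y'=I$;
3. $\|v_j^TDx'\|\ge\kappa\|Dx'\|$ for $x'=x$ and $x'=I$;
4. $\|Tu_i\|\ge\kappa\|T\|$ and $|v_j^TTu_i|\ge\kappa\|Tu_i\|$.

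For an inequality on line 2, reveal the blocks from left to right. It fails at $k$ prescribed values of $i$ with probability at most $(2\delta)^k$. So it fails at more than $N/40$ values with probability at most $2^N(2\delta)^{N/40}\le e^{-N}$. The same applies to the first inequality on line 4 for each fixed $j$, after conditioning on $D$.

For line 3, reveal the blocks from right to left. The same applies to the second inequality on line 4 for each fixed $i$, after conditioning on $b_1,\dots,b_i$.

Outside an event of probability $O(Ne^{-N})$, each condition therefore fails for at most $N'N/40$ pairs. Since $8N/40<N'$, some pair satisfies all eight.

*Step 3: conclusion.* For this pair write $A=BMD$ with $M=b_i\cdots b_j$, and put $u=u_M$, $v=v_M$. The stack has at least $N/4$ indices in $[i,j]$. Lemma 6 with $a=\kappa^2$ gives $\gamma(M)\le4^{-N/4}$ and
$$\|y'Bu\|\ge\tfrac\kappa2\|y'B\|,\qquad\|v^TDx'\|\ge\tfrac\kappa2\|Dx'\|,\qquad|v^TTu|\ge\tfrac{\kappa^2}2\|T\|.$$
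By (2), the following hold up to factors $1+O(\gamma(M))$:
$$\begin{aligned}\|y'Ax'\|&\approx\|M\|\,\|y'Bu\|\,\|v^TDx'\|,\\ \|AzA\|=\|BMTMD\|&\approx\|M\|^2\,\|Bu\|\,|v^TTu|\,\|v^TD\|,\\ \rho(zA)=\rho(TM)&\approx\|M\|\,|v^TTu|.\end{aligned}$$
For the last line, note that $\rho$ is Lipschitz near the compact set of rank one matrices of norm at most $1$ whose trace has modulus at least $\kappa^2/2$. Indeed, the dominant eigenvalue is simple there.

These formulas give (3) and (4). They also give $\|A\|\ge c\|B\|\|M\|\|D\|$, and hence $\gamma(A)\le C\gamma(M)$. ∎

## 3. The Banach space: proof of Theorem 4(a) and (b)

Since $\mathbb E(1+L(g_1))^p<\infty$, there is a nondecreasing $\Psi:[0,\infty)\to[0,\infty)$ with $\Psi(l)/(1+l)^p\to\infty$ and $\mathbb E\Psi(L(g_1))<\infty$. Put
$$w=1+\varepsilon\Psi,\qquad\bar w=\mathbb E\,w(L(g_1)),\qquad d\mu'(g)=\bar w^{-1}w(L(g))\,d\mu(g).$$
Take $\varepsilon>0$ so small that Proposition 7 applies to $\mu'$ and $\theta:=\bar w\vartheta<1$. Write $\mathbb P',\mathbb E'$ for the walk driven by $\mu'$. Define
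$$[\varphi]=\sup_{n\ge0}\ \sup_{x,x'\in\mathbb S}\ \vartheta^{-n}\,\mathbb E'\big|\varphi(A_n\cdot x)-\varphi(A_n\cdot x')\big|,\qquad\|\varphi\|_{\mathcal B}=\|\varphi\|_\infty+[\varphi].$$
Let $\mathcal B$ be the space of Borel functions of finite norm. It is complete because $[\cdot]$ is lower semicontinuous under uniform convergence.

Write $X=A_n\cdot x$ and $X'=A_n\cdot x'$, and fix $y\ne0$. By (3), outside an event of $\mathbb P'$-probability $O(\vartheta^n)$, both $\sigma(y,X)$ and $\sigma(y,X')$ equal $\log(\|yA_n\|/\|A_n\|)+O(\vartheta^n)$. Thus, outside that event,
$$|\sigma(y,X)-\sigma(y,X')|\le C\vartheta^n.\tag{5}$$
In particular $\|\varphi_{y,t}\|_{\mathcal B}\le C(1+|t|)$.

For $F\in C^1(\mathbb R)$, put
$$|F|_w=\sup_u\frac{|F(u)|}{w(|u|)},\qquad P_F\varphi(x)=\int F(\sigma(g,x))\varphi(g\cdot x)\,d\mu(g).$$
On $[-L(g),L(g)]$ we have $|F|\le|F|_w\,w(L(g))$ and $|F'|\le|F'|_w\,w(L(g))$. Hence $\|P_F\varphi\|_\infty\le\bar w|F|_w\|\varphi\|_\infty$, and
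$$\begin{aligned}\mathbb E'|P_F\varphi(X)-P_F\varphi(X')|\le{}&\bar w|F|_w\int\mathbb E'|\varphi(g\cdot X)-\varphi(g\cdot X')|\,d\mu'(g)\\&+\|\varphi\|_\infty\int\mathbb E'\big|F(\sigma(g,X))-F(\sigma(g,X'))\big|\,d\mu(g).\end{aligned}$$
The first integral is at most $\vartheta^{n+1}[\varphi]$ by definition. Bound the second by (5) with $y=g$. We obtain
$$[P_F\varphi]\le\theta|F|_w[\varphi]+C\big(|F|_w+|F'|_w\big)\|\varphi\|_\infty,\tag{6}$$
and the last term is absent when $F$ is constant. In particular $\|P_F\|\le C(|F|_w+|F'|_w)$.

*Proof of (a).* For $F(u)=e^{itu}-e^{it'u}$, we have $|F|_w+|F'|_w\to0$ as $t'\to t$, because $w(l)\to\infty$. This proves continuity.

Now let $q=\lfloor p\rfloor\ge1$ and $F(u)=e^{itu}-\sum_{j\le q}(itu)^j/j!$. With $a=|t|(1+|u|)$,
$$|F(u)|+|F'(u)|\le C\min(a^q,a^{q+1}).$$
This is $O(|t|^{q+1})$ for bounded $u$, and at most $C|t|^p(1+|u|)^p$ for all $u$. Since $(1+l)^p/w(l)\to0$, we get $\|P_F\|=o(|t|^p)$. The operators associated with the monomials $u^j$, $j\le q$, are bounded by (6). ∎

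*Proof of (b).* By (6), $[P_0^n\varphi]\le\theta^n[\varphi]$. The term $n=0$ in the definition of $[\cdot]$ bounds the diameter of the range. So the closed convex hulls of the ranges of $P_0^n\varphi$ are nested and have diameter at most $\theta^n[\varphi]$. Define $\Pi_0\varphi$ to be their common point. ∎

## 4. Nonzero frequencies: proof of Theorem 4(c)

For $0<\eta<1$, let $\tau_\eta=\min\{k:\gamma(R_k)\le\eta\}$.

**Lemma 8.** *For each $\eta_0\in(0,1)$ there is $K\ge1$ such that $\mathbb P(\gamma(R_{\tau_\eta})\ge\eta/K)\ge0.9$ for all $\eta\in(\eta_0,1)$. Under a first moment one may take $\eta_0=0$.*

*Proof.* The first claim follows from $\gamma(R_{\tau_\eta})\ge\gamma(R_{\tau_{\eta_0}})>0$.

For the second, put $Y_k=-\log\gamma(R_k)$, so that $Y_{k+1}-Y_k\le2L(g_{k+1})$. For every $h\in G$,
$$\gamma(hR_k)\le\gamma(h)\gamma(R_k)\,\|h\|^2/\|hu_{R_k}\|^2.$$
By Lemma 5, a unit vector spanning $\lim[u_{R_k}]$ is $(2\kappa,1/4)$-spread for some $\kappa>0$. By the Fact, there is $k_0$ such that, with probability at least $3/4$, for all $k\ge k_0$ the vector $u_{R_k}$ is within $\kappa$ of that vector up to sign and $\gamma(R_k)<\kappa^2/e$. Therefore, for every $h$,
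$$\mathbb P\big(\gamma(hR_k)<\gamma(h)/e\ \text{ for all }k\ge k_0\big)\ge1/2.$$

By the strong Markov property, $(Y_k)$ visits a given unit interval more than $jk_0$ times with probability at most $2^{-j}$. So the expected number of visits is at most $2k_0$. Put $b=-\log\eta$ and split according to the interval $[b-j-1,b-j)$ containing $Y_{\tau_\eta-1}$. This gives
$$\mathbb P(Y_{\tau_\eta}>b+\log K)\le2k_0\sum_{j\ge0}\mathbb P\big(2L(g_1)>j+\log K\big),$$
which tends to $0$ as $K\to\infty$. ∎

**Lemma 9.** *Let $t_1,t_2$ be as in Theorem 4(c). There are $c_0\in(0,\frac12)$ and $C_0$ with the following property. Let $t_1\le|t|<t_2$ and $l\ge C_0\log(2+|t|)$, and let $B,D$ be independent with law $\mu^{*l}$. Then, for all Borel functions $a,b$ bounded by $1$,*
$$\big|\mathbb E\big[\|BD\|^{it}a(B)b(D)\big]\big|\le1-c_0.$$

*Proof.* By optimizing first $a$ and then $b$, we may assume that $|a|=|b|=1$ and that the expectation is a real number $1-\xi\ge0$. The variable $\|BD\|^{it}a(B)b(D)$ is then at $L^2$ distance $\sqrt{2\xi}$ from $1$.

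Consider any coupling $(B_1,B_2,D_1,D_2)$ in which each pair $(B_i,D_j)$ has the law of $(B,D)$. Multiplying the four corresponding variables, two of them conjugated, cancels $a$ and $b$. Hence
$$\|e^{it\Delta}-1\|_{L^2}\le4\sqrt{2\xi},\qquad\Delta=\log\frac{\|B_1D_1\|\,\|B_2D_2\|}{\|B_1D_2\|\,\|B_2D_1\|}.\tag{7}$$
We construct a coupling for which the left side is bounded below.

Take $\kappa$ from Lemma 5 with $\delta=0.01$, and put
$$\eta=\frac{\kappa^4}{2+2|t|},\qquad\tau=\min(\tau_\eta,\lfloor l/2\rfloor),\qquad M=R_\tau.$$
Given $(\tau,M)$, let $B_1,B_2,W_1,W_2$ be independent, with $B_i\sim\mu^{*l}$ and $W_j\sim\mu^{*(l-\tau)}$. Put $D_j=MW_j$. By the strong Markov property, this coupling has the required marginals.

We use the following observation. If $\xi_1,\dots,\xi_k$ are independent and $(\kappa,\delta)$-spread, and $\Theta$ is a $k$-linear form, then
$$\mathbb P\big(|\Theta(\xi_1,\dots,\xi_k)|<\kappa^k\|\Theta\|\big)\le k\delta.\tag{8}$$
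Indeed, testing the last $k-1$ arguments at a maximizer shows that $\|\Theta(\xi_1,\cdot)\|\ge\kappa\|\Theta\|$ with probability at least $1-\delta$. Induction then gives (8).

Put $m_{ij}=v_{B_i}^TMu_{W_j}/\|M\|$. Each $m_{ij}$ is a bilinear form of norm $1$, and
$$\det(m_{ij})=\big\langle v_{B_1}\wedge v_{B_2},\ (\wedge^2M)(u_{W_1}\wedge u_{W_2})\big\rangle/\|M\|^2$$
is a $4$-linear form of norm $\gamma(M)$. For $C_0$ large, the following hold simultaneously with probability at least $1/2$:

- $|m_{ij}|\ge\kappa^2$ for all $i,j$, and $|\det(m_{ij})|\ge\kappa^4\gamma(M)$. By (8), this fails with probability at most $0.12$.
- $\gamma(R_{\tau_\eta})\ge\eta/K$. By Lemma 8, this fails with probability at most $0.1$.
- $\tau=\tau_\eta$, and $\gamma(B_i),\gamma(W_j)\le C\vartheta^{l/2}$ for all $i,j$. By Proposition 7, this fails with probability at most $0.1$.

On this event, (2) gives
$$\Delta=\log|1+\zeta|+O(\vartheta^{l/2}),\qquad\zeta=\frac{\det(m_{ij})}{m_{12}m_{21}},\qquad\frac{\kappa^4\eta}K\le|\zeta|\le\frac1{2+2|t|}.$$
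Hence $c_1\le|t\log(1+\zeta)|\le1$, where $c_1=\kappa^8t_1/(4K(1+t_1))$. After enlarging $C_0$, we have $c_1/2\le|t\Delta|\le2$ with probability at least $1/2$. Now (7) bounds $\xi$ from below. ∎

*Proof of Theorem 4(c).* Iterating (6) and using $\|P_t\varphi\|_\infty\le\|\varphi\|_\infty$ gives, for some $C_1\ge1$,
$$[P_t^n\varphi]\le\theta^n[\varphi]+C_1(1+|t|)\|\varphi\|_\infty.\tag{9}$$
In the norm $\|\varphi\|_{(t)}=\max\{\|\varphi\|_\infty,\ [\varphi]/(2C_1(1+|t|))\}$, all powers of $P_t$ therefore have norm at most $3/2$.

Let $\|\varphi\|_{(t)}\le1$. With $B,D$ as in Lemma 9,
$$P_t^{2l}\varphi(x)=\mathbb E\big[\|BDx\|^{it}\varphi(B\cdot(D\cdot x))\big].$$
Since $\mu\le\bar w\mu'$, replacing the last factor by $\varphi(B\cdot I)$ costs at most $\theta^l[\varphi]$. Next condition on $B$ and apply (3) with $y=B$ and $A=D$. We get
$$P_t^{2l}\varphi(x)=\mathbb E\Big[\|BD\|^{it}\,\varphi(B\cdot I)\,\big(\|Dx\|/\|D\|\big)^{it}\Big]+O\big((1+|t|)\theta^l\big).$$

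Take $l=\lceil C_2\log(2+|t|)\rceil$ with $C_2$ large. Lemma 9 and (9) give $\|P_t^{2l}\varphi\|_{(t)}\le1-c_0/2$. Iterating this bound and comparing $\|\cdot\|_{(t)}$ with $\|\cdot\|_{\mathcal B}$ proves (c). ∎

## 5. Characteristic functions

Put $\psi_n(t)=\mathbb Ee^{itZ_n}$, where the value $Z_n=-\infty$ contributes zero.

We need a truncation. Let $\widetilde Z_n=Z_n$ if $|Z_n|\le3\sum_{i\le n}L(g_i)+C$, with $C$ as in (3), and let $\widetilde Z_n=0$ otherwise. Then
$$\mathbb P(\widetilde Z_n\ne Z_n)\le C\vartheta^n,\qquad\mathbb E|\widetilde Z_n|^p\le Cn^p\quad\text{if }p\ge1.\tag{10}$$
The first bound follows from (3). For the spectral radius no truncation occurs.

**Proposition 10.** *The following hold uniformly over all observables.*

*(a) There are $t_0>0$, $\theta_2<1$, and a continuous function $\Lambda$ independent of the observable, with $\Lambda(0)=1$ and $|\Lambda|\le1$, such that*
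$$\psi_n(t)=\Lambda(t)^n\big(H(t)+O(\theta_2^n)\big)\qquad(|t|\le t_0).$$
*Here $H$ is bounded and $H(t)\to1$ as $t\to0$. For the spectral radius, $H\equiv1$.*

*(b) If $p\ge2$ and $q=\lfloor p\rfloor$, there are real $\chi_j$ and bounded real $h_j$, with $\chi_1=\lambda$ and $\chi_2=s^2$, such that*
$$\log\Lambda(t)=\sum_{j=1}^q\frac{\chi_j(it)^j}{j!}+o(|t|^p),\qquad H(t)=1+\sum_{j=1}^{q-2}h_j(it)^j+O(|t|^{q-1}).$$

*(c) On each compact subset of $\mathbb R\setminus\{0\}$, $\psi_n(t)=O(e^{-cn})$. If $p\ge1$ and $t_1>0$, there is $c_2\in(0,\frac12)$ such that $\psi_n(t)=O(e^{-\sqrt n})$ for $t_1\le|t|\le e^{c_2\sqrt n}$.*

*Proof of (a).* By Theorem 4(a), (b) and perturbation of a simple isolated eigenvalue,
$$P_t^n=\Lambda(t)^n\Pi_t+O(\theta_1^n)\qquad(|t|\le t_0).$$
Here $\theta<\theta_1<1$, and $\Pi_t$ is a rank one projection depending continuously on $t$. We have $|\Lambda|\le1$ because $P_t$ does not increase the supremum norm.

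Put $H_{y,x}(t)=\Pi_t\varphi_{y,t}(x)$. Shrink $t_0$ so that $|\Lambda|\ge\theta_1^{1/6}$, $|\Lambda-1|\le1/2$ and $|H_{I,I}|\ge1/2$. Put $\theta_2=\theta_1^{1/4}$. The formula follows for $Z_n=\log\|yA_nx\|$, with $H=H_{y,x}$.

For the spectral radius, let $l=\lfloor n/2\rfloor$. Take independent $B,B'\sim\mu^{*l}$ and $D\sim\mu^{*(n-l)}$, and put $\bar D=D/\|D\|$. By (4) with $z=B$ and $A=D$, for every real $t$,
$$\psi_n(t)=\mathbb E\big[\|D\|^{it}\|\bar DB\bar D\|^{it}\big]+O\big((1+|t|)\vartheta^{n/2}\big).\tag{11}$$
For $|t|\le t_0$, conditioning on $D$ gives
$$\psi_n(t)=\Lambda^lJ+O(\theta_1^{n/2}),\qquad J=\mathbb E\big[\|D\|^{it}H_{\bar D,\bar D}\big].$$

To evaluate $J$, apply (3) with $y=B'$, $A=D$ and $x=B$:
$$\mathbb E\|B'DB\|^{it}=\mathbb E\big[\|D\|^{it}\|B'\bar D\|^{it}\|\bar DB\|^{it}\big]+O(\vartheta^{n/2}).$$
Since $\Pi_t$ has rank one, $H_{I,\bar D}H_{\bar D,I}=H_{I,I}H_{\bar D,\bar D}$. Conditioning on $D$ again, we obtain
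$$\Lambda^{n+l}H_{I,I}=\Lambda^{2l}H_{I,I}\,J+O(\theta_1^{n/2}).$$
Therefore $\psi_n(t)=\Lambda^n(1+O(|\Lambda|^{-3n/2}\theta_1^{n/2}))=\Lambda^n(1+O(\theta_2^n))$.

Finally, for every observable, (10) gives
$$H(t)=\Lambda(t)^{-n}\,\mathbb Ee^{it\widetilde Z_n}+O(\theta_2^n).\tag{12}$$
The truncation bound on $|\widetilde Z_n|$ does not depend on the observable. Letting $t\to0$ and then $n\to\infty$ shows that $H(t)\to1$ uniformly.

*Proof of (b).* A simple isolated eigenvalue is an analytic function of the operator. So Theorem 4(a) gives the expansion of $\log\Lambda$.

For $|t|\le\min(t_0,1/n)$, expand both factors of (12) in the variable $nt$, using (10). This gives
$$H(t)=U_n(t)+O(|nt|^q+\theta_2^n),$$
where $U_n$ is a polynomial of degree at most $q-1$, with $U_n(0)=1$ and coefficients $O(n^q)$.

Put $\beta=\theta_2^{1/q}$. For large $n$ and $|t|\le\beta^n$, the error is $O(n^q\beta^{qn})$. Thus $U_{n+1}-U_n=O(n^q\beta^{qn})$ on $|t|\le\beta^{n+1}$, and its $j$-th coefficient is $O(n^q\beta^{(q-j)n})$. Hence $U_n$ converges to a polynomial $U$ with uniformly bounded coefficients, and $H-U=O(n^q\beta^{qn})$ on $|t|\le\beta^n$. Choosing $n$ with $\beta^{n+1}<|t|\le\beta^n$ gives $H-U=O(|t|^{q-1})$.

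The $\chi_j$ and $h_j$ are real because $\Lambda(-t)=\overline{\Lambda(t)}$ and $H(-t)=\overline{H(t)}$. By (a), the characteristic function of $(\log\|A_n\|-n\chi_1)/\sqrt n$ tends to $e^{-\chi_2t^2/2}$. Comparison with the central limit theorem of [BQa] identifies $\chi_1$ and $\chi_2$.

*Proof of (c).* Theorem 4(c), together with (11) for the spectral radius, gives
$$|\psi_n(t)|\le C(1+|t|)^2\exp\big(-cn/\log(2+|t|)\big)\qquad(t_1\le|t|<t_2).$$
Both claims follow, the second by taking $c_2$ small. ∎

## 6. Proofs of Theorems 1 and 2

### Proof of Theorem 1

Put $\varepsilon=n^{-1/2}$. Define polynomials $S_j$ by the formal identity in $\varepsilon$
$$\Big(1+\sum_{j=1}^{q-2}h_j(\varepsilon z/s)^j\Big)e^{W(z)}=1+\sum_{j\ge1}\varepsilon^jS_j(z),\qquad W(z)=\sum_{j=3}^q\frac{\chi_j}{j!}\,\varepsilon^{j-2}(z/s)^j.$$
Since $S_j(0)=0$, we have $S_j(-d/du)\Phi=Q_j\phi$ for a polynomial $Q_j$. For example,
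$$Q_1(u)=\frac{\chi_3}{6s^3}(1-u^2)-\frac{h_1}s.$$
The function $G_n=\Phi+\phi\sum_{j=1}^{q-2}\varepsilon^jQ_j$ has uniformly bounded derivative. Its Fourier–Stieltjes transform is
$$\widehat G_n(t)=e^{-t^2/2}\Big(1+\sum_{j=1}^{q-2}\varepsilon^jS_j(it)\Big).$$

Let $f_n$ be the characteristic function of $(\widetilde Z_n-n\lambda)/(s\sqrt n)$. By (10) and Esseen's smoothing inequality, the left side of (1) is at most
$$C\int_{|t|\le n^p}\frac{|f_n(t)-\widehat G_n(t)|}{|t|}\,dt+Cn^{-p}.$$
Fix a small $t_1\in(0,t_0)$ and split the integral into three ranges.

*Range $|t|\le n^{-p}$.* By (10) the integrand is $O(\sqrt n)$. This range contributes $O(n^{1/2-p})$.

*Range $st_1\sqrt n\le|t|\le n^p$.* By Proposition 10(c) and (10), this range contributes $O(e^{-\sqrt n}\log n)$.

*Range $n^{-p}\le|t|\le st_1\sqrt n$.* By Proposition 10(a) and (b),
$$f_n(t)=e^{-t^2/2+W(it)+E}\,H(\varepsilon t/s)+O(\theta_2^n),\qquad|E|\le\varepsilon^{p-2}|t|^p\,\omega(\varepsilon t),$$
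where $\omega$ is bounded and tends to $0$ at $0$. Also $|W(it)|\le C\varepsilon|t|^3$, and $|W(it)|+|E|\le t^2/4$ if $t_1$ is small.

Remove $E$, expand $e^W$ and $H$ to order $q-2$, and discard the powers $\varepsilon^j$ with $j\ge q-1$. This gives
$$|f_n(t)-\widehat G_n(t)|\le Ce^{-t^2/4}\Big(\varepsilon^{p-2}|t|^p\omega(\varepsilon t)+\varepsilon^{q-1}|t|(1+|t|)^C\Big)+C\theta_2^n.$$
Since $q-1>p-2$, dominated convergence shows that this range contributes $o(\varepsilon^{p-2})$. ∎

### Proof of Theorem 2

For a compact interval $I$ and $T>0$, Selberg's construction [Va] gives continuous integrable functions $F_-\le\mathbf 1_I\le F_+$. Their Fourier transforms are supported in $[-T,T]$, and $\|F_\pm-\mathbf 1_I\|_1=2\pi/T$. Fourier inversion yields
$$\Big|\mathbb P(Z_n\in I)-\int_I\frac1{2\pi}\int_{-T}^Te^{-itu}\psi_n(t)\,dt\,du\Big|\le\frac1T\int_{-T}^T|\psi_n(t)|\,dt.\tag{13}$$

In case (a) put $a_n=s\sqrt n$, $b_n=n\lambda$ and $f=\phi$. In both cases let $\widehat f$ be the characteristic function of the limit law. We shall show that $a_n\to\infty$, that $\widehat f$ is integrable, and that, uniformly in the observable,
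$$\int_{|t|\le Ta_n}\big|e^{-itb_n/a_n}\psi_n(t/a_n)-\widehat f(t)\big|\,dt\to0.\tag{14}$$
Given this, (13) and the uniform continuity of $f$ bound the expressions in Theorem 2 by $o(1)+O(1/(T\ell))$.

*(a)* Choose $t_1\le t_0$ so that $|\Lambda(t)|\le e^{-s^2t^2/4}$ for $|t|\le t_1$, and take $T=e^{c_2\sqrt n}$. On $|t|\le t_1a_n$, use Proposition 10(a), (b) and dominated convergence. On the remaining range use Proposition 10(c). This proves (14), and the theorem follows with $c=c_2/2$.

*(b)* If $a_n$ were bounded along a subsequence, then $\log\|A_n\|-b_n$ would be tight along it. Its characteristic functions would then stay away from zero at a small fixed $t\ne0$, contradicting Proposition 10(c). So $a_n\to\infty$, and Proposition 10(a) gives
$$e^{-itb_n/a_n}\Lambda(t/a_n)^n\to\widehat f(t)\quad\text{locally uniformly.}$$
Consequently, the characteristic functions of $(\log\|A_{jn}\|-jb_n)/a_n$ and $(\log\|A_{n+1}\|-b_n)/a_n$ tend to $\widehat f^{\,j}$ and $\widehat f$ respectively. By convergence of types, the limit law is stable and $a_{n+1}/a_n\to1$. In particular $|\widehat f(t)|=e^{-c|t|^\alpha}$ with $\alpha\in(0,2]$.

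Put $V=-\log|\Lambda|$. Then $nV(t/a_n)\to c|t|^\alpha$ locally uniformly. Since $a_{n+1}/a_n\to1$, the function $V$ is regularly varying of index $\alpha$ at $0$. Potter's bound gives, for small $t_1$ and large $n$,
$$|\Lambda(t/a_n)|^n\le e^{-c'|t|^{\alpha/2}}\qquad(1\le|t|\le t_1a_n).$$
Also $a_n=e^{o(n)}$. Dominated convergence and Proposition 10(c) prove (14) for each fixed $T$. Let $n\to\infty$ and then $T\to\infty$. ∎

### Sharpness of the moment exponent

**Proposition 11.** *Suppose that $|\det g_1|=1$ almost surely and that $\mu$ has a second moment. If (1) holds for $\log\|A_n\|$, for some $p>2$ and some polynomials $Q_j$, then $\mu$ has moments of all orders less than $p$.*

*Proof.* Put $x_n=\sqrt n\log n$ and $\pi_n=\mathbb P(\log\|g_1\|>2x_n)$. The second moment gives $n\pi_n\to0$. By (1), the event $E=\{\log\|A_n\|>n\lambda+x_n\}$ has probability $O(n^{1-p/2})$.

For $n/3\le j\le2n/3$, write $A_n=Bg_jD$. Then $\|A_n\|\ge\|B\|\|D\|\,|v_B^Tg_ju_D|$. By Lemma 5 and (8), conditionally on $g_j$, the last factor is at least $\kappa^2\|g_j\|$ with probability at least $3/4$. With probability tending to one, $\log\|B\|+\log\|D\|\ge n\lambda-x_n/2$ and $\log\|g_i\|\le2x_n$ for all $i\ne j$.

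So, for large $n$, with probability at least $\pi_n/2$, the event $E$ occurs and $j$ is the only index with $\log\|g_j\|>2x_n$. These events are disjoint as $j$ varies, so $\pi_n=O(n^{-p/2})$. Since $L(g_1)\le(d-1)\log\|g_1\|$, the claim follows. ∎

## 7. Proof of Theorem 3

We use two results from [BQb].

- There are representations $\pi_1,\dots,\pi_r$ of $\mathbf G$ on Euclidean spaces, and linear coordinates on $\mathfrak a$, in which $\mathsf c(g)=(\log\|\pi_k(g)\|)_k$ and $\mathsf j(g)=(\log\rho(\pi_k(g)))_k$. Each $\pi_k(\Gamma_\mu)$ is strongly irreducible and proximal. An element $g$ is *loxodromic* when every $\pi_k(g)$ has a simple dominant eigenvalue.
- Benoist's theorem [BQb, Theorem 7.4]: the vectors $\mathsf j(gh)-\mathsf j(g)-\mathsf j(h)$, with $g,h,gh\in\Gamma_\mu$ loxodromic, generate a dense subgroup of $\mathfrak a$.

**Vector notation.** Replace $\mathbb S$ by the product of the $r$ unit spheres of matrices, and $L$ by $\max_kL\circ\pi_k$. Let $\sigma$ take values in $\mathbb R^r$ with the maximum norm. For $t\in\mathbb R^r$, read $\|x\|^{it}$ as $\prod_k\|x_k\|^{it_k}$.

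Proposition 7 holds in all $r$ representations at once, by a union bound. Section 3 applies unchanged, with $F'$ the gradient. So do the deduction of Theorem 4(c) from Lemma 9, Proposition 10(a), the expansion of $\log\Lambda$, and the first claim of Proposition 10(c). It remains to supply Lemma 9 for $t$ in a compact subset of $\mathbb R^r\setminus\{0\}$.

**Cancellation.** Let $\nu$ and $\nu^*$ now be the joint laws of the $r$ limit lines. They are stationary, so their supports are invariant under $\Gamma_\mu$ and its transpose respectively. Let $\Omega$ and $\Omega^*$ be the sets of tuples of nonzero vectors lying above these supports. For $v\in\Omega^*$ and $u\in\Omega$, put
$$K(v,u)=\prod_k|\langle v_k,u_k\rangle|^{it_k}$$
whenever no factor vanishes. By the Fact, any finitely many $u$ admit a common $v$ for which $K(v,u)$ is defined.

Use (7) with four independent matrices $B_1,B_2,D_1,D_2$. As $l\to\infty$, the vector $\Delta$ converges in law, by (2) and the Fact. So $\mathbb E|e^{i\langle t,\Delta\rangle}-1|^2$ converges, locally uniformly in $t$, to the continuous function
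$$\int\Big|\frac{K(v,u)K(v',u')}{K(v,u')K(v',u)}-1\Big|^2\,d\nu^*(v)\,d\nu^*(v')\,d\nu(u)\,d\nu(u').$$
It suffices to show that this vanishes only at $t=0$.

Suppose it vanishes at $t$. By continuity, for $u,u'\in\Omega$ the ratio $J(u,u')=K(v,u)/K(v,u')$ does not depend on $v\in\Omega^*$, wherever it is defined. Hence
$$J(u,u')J(u',u'')=J(u,u''),\qquad J(gu,gu')=J(u,u')\quad(g\in\Gamma_\mu).$$
It follows that $\chi(g)=J(gu,u)$ does not depend on $u$, and that $\chi(gh)=\chi(g)\chi(h)$.

If $g\in\Gamma_\mu$ is loxodromic, its tuple of dominant eigenlines equals $\lim g^n[u]$ for $\nu$-almost every $[u]$. It therefore lies in the support of $\nu$. Evaluating $\chi$ there gives $\chi(g)=e^{i\langle t,\mathsf j(g)\rangle}$. Benoist's theorem now forces $t=0$.

**Conclusion.** We have shown that $\psi_n$ decays exponentially on compact subsets of $\mathbb R^r\setminus\{0\}$. Near $0$ we have $\psi_n=\Lambda^n(H+O(\theta_2^n))$, with $H(t)\to1$ and
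$$\log\Lambda(t)=i\langle t,\vec\lambda\rangle-\tfrac12\Sigma(t)+o(|t|^2).$$
The central limit theorem identifies the linear term, and identifies $\Sigma$ with the positive definite covariance form of $\phi_\mu$.

Fourier inversion and dominated convergence prove Theorem 3 for continuous integrable $F$ with compactly supported Fourier transform. Every real $F\in C_c(\mathfrak a)$ lies between two such functions whose integrals are arbitrarily close. This completes the proof. ∎
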